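\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Yang-Baxter maps with binomial Lax matrices\\ and the Gibbs flow of the Heisenberg magnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The continuum limit of Yang-Baxter maps with $n\times n$ binomial Lax
matrices is obtained for equilibrium random initial data. The Lax
matrices act as commuting Darboux transformations on Brownian paths in
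a Grassmannian and preserve their law. We use them to prove that the
continuous Heisenberg magnet on the line, with values in the sphere or
in any complex Grassmannian, has a unique global flow that preserves its
Gibbs measure. This flow is the limit of the Yang-Baxter lattice and of
the Ishimori chain. It also gives an invariant dynamics of white noise
for the focusing cubic Schr\"odinger equation, modulo a constant phase.
\end{abstract}

\tableofcontents

\section{Introduction}

Set theoretical solutions of the quantum Yang-Baxter equation were
proposed for study by Drinfeld \cite{drin}. Veselov \cite{ves} named
them Yang-Baxter (YB) maps and made them a subject of dynamics. Many of
them arise from the re-factorization of a product of two Lax matrices.
Kouloukas and Papageorgiou \cite{kp} studied this re-factorization for
binomial matrices $X-\zeta A$ of any size, and recovered among their
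examples a map of Goncharenko and Veselov \cite{gv}. They left open the
initial value problems on the associated lattices and the continuum
limits of these lattices.

On Grassmannians these maps define magnets in discrete space and time
\cite{hof,psw,krp,kip}. Their formal continuum limit is the Heisenberg
magnet, or one-dimensional Schr\"odinger map equation,
\begin{equation}\label{HM}
S_t=-i\,(SS_x)_x,\qquad S=S^*,\quad S^2=I .
\end{equation}
For $2\times2$ matrices $S=s\cdot\sigma$, with $s$ a unit vector and
$\sigma$ the Pauli matrices, this is $s_t=s\times s_{xx}$. The equation
is integrable \cite{tak,tu}, and the Hasimoto transformation
\cite{has,zt} takes it to the focusing cubic nonlinear Schr\"odinger
(NLS) equation.

The data of statistical mechanics are far from smooth. Under the Gibbs
measure of (\ref{HM}) the function $S$ is a Brownian path, and its
Hasimoto transform is white noise. White noise does not decay, and it
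lies just below the sharp range $H^s$, $s>-1/2$, of well-posedness for
NLS \cite{hkv}. The invariance of the Gibbs measure for the Heisenberg
magnet and the invariance of white noise for focusing NLS are the two
open problems discussed by Angelopoulos, Killip and Visan \cite{akv},
who solved their analogues for the Ishimori and Ablowitz--Ladik chains.
See \cite{oqv} for formal invariance on the circle. For the KdV equation,
invariance of white noise was proved by Quastel and Valk\'o \cite{qv} on
the circle and by Killip, Murphy and Visan \cite{kmv} on the line. We
know of no earlier construction of a flow for the Gibbs data of
(\ref{HM}).

In this work we settle the first problem on the line, for all complex
Grassmannians. Equation (\ref{HM}) has a global solution for almost every
Gibbs datum, and these solutions form a measure preserving group. They
are unique among all weak solutions whose law at each time is bounded by
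a multiple of the Gibbs measure (Theorem \ref{main}). The YB lattice
converges to this flow at low temperature (Theorem \ref{limit}), and so
does the chain of \cite{akv} (Corollary \ref{ishi}). The second problem
is settled modulo a phase that is constant in space (Corollary
\ref{nls}). We do not determine that phase.

The strategy is the method of commuting flows of Killip and Visan
\cite{kv,kmv}. In place of Hamiltonian flows we use the Darboux
transformations given by the binomial Lax matrices. Such transformations
served as time steps for smooth and polygonal curves in \cite{psw}. Here
they have two advantages: they are bounded, and they preserve the Gibbs
measure exactly. The latter property is an analogue of the Brownian
Burke theorem \cite{oy}; related properties of YB maps are studied in
\cite{su}. The Riccati diffusion behind it was considered, for the
scalar Zakharov--Shabat operator, in \cite{km}. Our uniqueness class is
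that of DiPerna--Lions and Ambrosio \cite{dl,amb}, and the compactness
step follows Albeverio and Cruzeiro \cite{ac}.

Section \ref{sec2} introduces the maps, the Gibbs measure and the notion
of solution. In section \ref{sec3} we construct the Darboux
transformations of Brownian paths. We show that they commute, that they
approximate (\ref{HM}), and that they take solutions to solutions.
Section \ref{sec4} contains the construction of the flow and the three
applications. Section \ref{sec5} lists some questions that remain.

\section{Yang-Baxter maps on Grassmannians and the Heisenberg magnet}\label{sec2}

Fix $0<m<n$. Let $\G$ be the set of Hermitian $n\times n$ matrices $X$
with $X^2=I$ whose $(-1)$-eigenspace has dimension $m$. We identify $X$
with this eigenspace. Thus $\G$ is a Grassmannian, and
$GL_n(\mathbb C)$ acts on it by $X\mapsto g[X]$. Put $Z=(I-X)/2$, and for
any matrix $A$ write $A_{21}=(I-Z)AZ$. The vector field on $\G$
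generated by $A$ is
\[
w_A(X)=-2\big(A_{21}+(A_{21})^*\big).
\]
We use the metric $|A|^2=\tr A^*A$ and the normalized volume $d\xi$ on
$\G$. The orthogonal projection of a Hermitian matrix $A$ to the tangent
space at $X$ is $\Pi_XA=(A-XAX)/2$. By equivariance, the Laplacian of the
inclusion map is a traceless combination of $X$ and $I$:
\begin{equation}\label{lap}
\Delta X=-c\,\big(X-n^{-1}(\tr X)I\big).
\end{equation}

\subsection{Binomial Lax matrices}

For $\nu=r+iy$ with $y>0$ we set
\begin{equation}\label{lax}
L(X;\nu,\zeta)=I-\zeta K(X;\nu),\qquad
K(X;\nu)=\frac{Z}{\nu}+\frac{I-Z}{\bar\nu}=\frac{rI+iyX}{|\nu|^2}.
\end{equation}
Up to $\zeta\mapsto1/\zeta$ and a scalar factor, this is a binomial Lax
matrix of \cite[Section 4]{kp} with leading term $I$. The matrix $K$ is a
multiple of a unitary one, and $K^{-1}=rI-iyX$. The kernel of
$L(X;\nu,\nu)$ is the range of $Z$, and
$L(\zeta)L(\bar\zeta)^*=(1-\zeta/\nu)(1-\zeta/\bar\nu)I$. The following
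form of the re-factorization is known \cite{gv,sv}.

\begin{prop}\label{refac}
Let $\alpha\ne\beta$ lie in the upper half-plane and let $X,Y,U,V\in\G$.
Then
\begin{equation}\label{fact}
L(U;\alpha,\zeta)L(V;\beta,\zeta)=L(Y;\beta,\zeta)L(X;\alpha,\zeta)
\quad\text{for all }\zeta
\end{equation}
if and only if $Y=L(X;\alpha,\beta)[V]$ and $U=L(V;\beta,\alpha)[X]$.
\end{prop}

\paragraph{Proof:}
Call the two sides $M'$ and $M$. The two conditions say that $M'$ and
$M$ have the same kernels at $\beta$ and at $\alpha$, so they are
necessary. Suppose that they hold. We have
$M(\zeta)M(\bar\zeta)^*=d(\zeta)I$, where $d$ has simple zeros at
$\alpha,\beta,\bar\alpha,\bar\beta$. Hence
$P=M'M^{-1}=M'(\zeta)M(\bar\zeta)^*/d(\zeta)$ has no pole at $\alpha$ or$\beta$, and by symmetry neither has $P^{-1}$. Since
$P(\zeta)=(P(\bar\zeta)^*)^{-1}$, there is no pole at $\bar\alpha$ or
$\bar\beta$ either. As $P$ is bounded at infinity, $P=P(0)=I$. \qed

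\medskip
So (\ref{fact}) defines a bijection $R_{\alpha,\beta}:(X,Y)\mapsto(U,V)$
of $\G\times\G$. It is a YB map, because the ordered factors of a triple
product are also determined by kernels. It does not change when $\alpha$
and $\beta$ are multiplied by the same positive number.

A \emph{lattice solution} assigns points of $\G$ to the edges of
$\mathbb Z^2$ so that (\ref{fact}) holds on every square. Here $X,Y$ lie
on the path $p,\,p+e_1,\,p+e_1+e_2$, and $V,U$ on the path
$p,\,p+e_2,\,p+e_1+e_2$. Arbitrary initial values on the staircase
$p_1-p_2\in\{0,1\}$ determine a unique lattice solution. For $n=2$ and
$(\alpha,\beta)=(1+i,-1+i)$ this is the model of Krajnik and Prosen
\cite{krp} with unit time step.

\subsection{The Gibbs measure and admissible solutions}

Let $\Omega=C(\R,\G)$, with locally uniform convergence. The \emph{Gibbs
measure} $\mu$ is the law of the stationary two-sided Brownian motion on
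$\G$ with generator $\frac12\Delta$. Its formal density is
$\exp(-\frac12\int|S_x|^2dx)$. Other temperatures reduce to this one by
the scaling $(x,t)\mapsto(\lambda x,\lambda^2t)$. The measure is invariant
under conjugation by $U(n)$, the translations $\theta_aS=S(\cdot+a)$, and
the reflection $\iota S=S(-\,\cdot)$.

For $\mu$-almost every $S$ the current $j=SS_x$ is the derivative of the
continuous function $J$ given by
\begin{equation}\label{cur}
dJ=S\circ dS=\tfrac12[S,dS],\qquad J(0)=0 .
\end{equation}
Here $\circ$ denotes the Stratonovich integral, and the last integral is
It\^o's. The increments of $J$ are limits in probability of the sums
$\frac12\sum[S(x_l),S(x_{l+1})]$, so $J$ is a measurable function of $S$.
By (\ref{lap}) it has martingale increments. Write
$\ip{f}{S}=\int fS\,dx$ and $\ip{f}{j}=\int f\,dJ$. For every
$p<\infty$,
\begin{equation}\label{mom}
\|S(x)-S(x')\|_{L^p(\mu)}\le C_p|x-x'|^{1/2},\qquad
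\|\ip{f}{j}\|_{L^p(\mu)}\le C_p\|f\|_{L^2}.
\end{equation}
Products of $j$ with $C^1$ functions are defined by integration by parts.
To a real $f\in C_c^\infty(\R)$ we associate the two functions on
$\Omega$
\[
F(S)=\ip{f}{S},\qquad \dot F(S)=i\ip{f'}{j}.
\]

An \emph{admissible solution} of (\ref{HM}) on a time interval is a
measurable random process $S(t)$ with values in $\Omega$ and with the
following two properties.
\begin{itemize}
\item[(A1)] There is a constant $C_0$ such that, for every $t$, the law
of $S(t)$ is at most $C_0\mu$.
\item[(A2)] For all $f$, $s$ and $t$, almost surely
$F(S(t))-F(S(s))=\int_s^t\dot F(S(u))\,du$.
\end{itemize}
Condition (A2) is the weak form of (\ref{HM}), and (A1) gives a meaning
to its right hand side. We write $S(x,t)=S(t)(x)$.

A \emph{cylinder function} is a bounded Lipschitz function of finitely
many $\ip{f_l}{S}$. Cylinder functions are dense in $L^1(\mu)$. On a
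compact subset of $\Omega$ the functions $F$ generate the topology. So
for tight families of random paths, closeness in probability can be
tested on the $F$'s.

\begin{lem}\label{reg}
Let $S(t)$ be an admissible solution.
\begin{itemize}
\item[\rm(a)] For every $p<\infty$,
$\|S(x,t)-S(x',s)\|_p\le C(|x-x'|^{1/2}+|t-s|^{1/4})$.
\item[\rm(b)] For $G\in L^1(\mu)$ we have
$\E|G(S(t))-G(S(s))|\le\omega(|t-s|)$, where $\omega(0+)=0$ and $\omega$
depends only on $G$ and $C_0$.
\end{itemize}
\end{lem}

\paragraph{Proof:}
For (a), let $f$ be a bump of unit mass and width $|t-s|^{1/2}$ centred
at $x$. By (\ref{mom}), $F(S(t))$ and $F(S(s))$ approximate $S(x,t)$ and
$S(x,s)$ within $C|t-s|^{1/4}$ in $L^p$. By (A2) their difference is at
most $C|t-s|\,\|f'\|_{L^2}=C|t-s|^{1/4}$. Statement (b) holds for cylinder
functions by (A2), and for all $G$ by density and (A1). \qed

\section{Binomial Darboux transformations of Brownian paths}\label{sec3}

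Let $\Phi(x,x_0;\zeta)$ be the fundamental solution of
$\Phi_x=i\zeta S\Phi$, where $S\in\Omega$. Fix $\nu=r+iy$ and put
$a=y/|\nu|^2$. A subspace transported by $\Phi(\cdot,x_0;\nu)$ solves the
Riccati equation
\begin{equation}\label{ric}
X_x=v_\nu(S,X),\qquad v_\nu(S,X)=w_{i\nu S}(X)=2y\,\Pi_XS+ir[S,X].
\end{equation}
With $K=K(X;\nu)$, define
\begin{equation}\label{dar}
\tilde S=KSK^{-1}=S-a\,v_\nu(S,X).
\end{equation}
The two expressions agree. Relative to $X$, both have the same diagonal
blocks as $S$, both are Hermitian, and both have $21$-block
$(\nu/\bar\nu)S_{21}$, since $1+2ia\nu=\nu/\bar\nu$. This also shows that
\begin{equation}\label{back}
v_{-\bar\nu}(\tilde S,X)=-v_\nu(S,X).
\end{equation}
Along a solution of (\ref{ric}) we have $K_x=iaX_x=i(S-KSK^{-1})$.
Therefore $L=L(X;\nu,\zeta)$ is a Darboux matrix:
\begin{equation}\label{int}
L_x+L\,(i\zeta S)=(i\zeta\tilde S)\,L .
\end{equation}
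Moreover $K^{-1}K_x=i[K^{-1},S]=-y[S,X]$, and so
\begin{equation}\label{drift}
[K^{-1}K_x,S]=4y\,\Pi_SX .
\end{equation}

\subsection{Invariance of the Gibbs measure}

If $S$ is a Brownian motion and $X$ solves (\ref{ric}), then $(S,X)$ is a
diffusion on $\G\times\G$ with generator
$\mathcal L_\nu=\frac12\Delta_S+v_\nu\cdot\nabla_X$. Its coefficients are
smooth, so its semigroup preserves $C^\infty$, and $C^\infty$ is a core.
Let
\begin{equation}\label{rho}
\rho(S,X)=c_y\exp(4y\tr SX)=c_y'\exp(-2y|S-X|^2)
\end{equation}
be a probability density on $\G\times\G$. Its marginals are uniform.

\begin{prop}\label{burke}
The density $\rho$ is invariant for $\mathcal L_\nu$. If $(S,X)$ is the
corresponding two-sided stationary diffusion, then
$(\tilde S(-x),X(-x))$ is the stationary diffusion with generator
$\mathcal L_{-\bar\nu}$. In particular both $S$ and $\tilde S$ have law
$\mu$.
\end{prop}

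\paragraph{Proof:}
Let $H=\tr SX$. Then $\nabla_SH=\Pi_SX$ and $\nabla_XH=\Pi_XS$, and both
have norm $\frac12|[S,X]|$. By (\ref{lap}), $\Delta_SH=\Delta_XH$. The
field $X\mapsto i[S,X]$ is a Killing field and preserves $H$. Hence
\[
\dv_X(\rho\,v_\nu)=\rho\,\big(2y\Delta_XH+8y^2|\Pi_XS|^2\big)
=\tfrac12\Delta_S\rho ,
\]
which is the invariance of $\rho$. The reversed process is generated by
the adjoint of $\mathcal L_\nu$ in $L^2(\rho)$, namely
\[
\mathcal L_\nu^*=\tfrac12\Delta_S+4y\,\Pi_SX\cdot\nabla_S-v_\nu\cdot\nabla_X .
\]
Pass to the coordinates $(\tilde S,X)$. For fixed $X$ the map
$S\mapsto\tilde S$ is an isometry that preserves $H$. So $\Delta_S$
becomes $\Delta_{\tilde S}$, and the measure $\rho$ keeps its form. When
$X$ moves with velocity $v_\nu$ and $S$ is fixed, (\ref{drift}) shows that
$\tilde S$ moves with velocity $K(4y\,\Pi_SX)K^{-1}$. This contribution of
the third term cancels the second term. By (\ref{back}), what remains is
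$\frac12\Delta_{\tilde S}+v_{-\bar\nu}(\tilde S,X)\cdot\nabla_X$. \qed

\medskip
Put $\delta=S-X$. From (\ref{rho}),
\begin{equation}\label{conc}
\|\delta(x)\|_p\le C_p\,y^{-1/2}.
\end{equation}
Fix $y_0$ such that $\E|\delta|^2<2$ for $y\ge y_0$. From now on all
parameters have imaginary part at least $y_0$.

\begin{prop}\label{weyl}
For the stationary diffusion and every $x$,
\begin{equation}\label{attr}
\E\int_\G\big|\Phi(x,x_0;\nu)[\xi]-X(x)\big|\,d\xi\longrightarrow0
\qquad\text{as }x_0\to-\infty .
\end{equation}
Thus $X=X_\nu^S$ is a function of $S$, and $X(x)$ depends only on
$S|_{(-\infty,x]}$. The map
\[
T_\nu S=S-a\,\partial_xX^S_\nu
\]
is a measure preserving bijection of $(\Omega,\mu)$ modulo null sets. It
commutes with translations and with $U(n)$.
\end{prop}

\paragraph{Proof:}
Let $\psi_x=i\nu S\psi$. If $\psi$ lies in the range of $Z$, then
$\ip{\psi}{S\psi}=-|\psi|^2+\frac12|\delta\psi|^2$, and so
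\[
(|\psi|^2)_x=-2y\ip{\psi}{S\psi}\ge2y(1-\tfrac12|\delta|^2)|\psi|^2 .
\]
For an arbitrary solution let $\psi'=(I-Z)\psi$. To differentiate
$|\psi'|^2$ at a point, we may subtract from $\psi$ a solution in the
range of $Z$ and assume that $Z\psi=0$ there. This gives
\[
(|\psi'|^2)_x=-2y\ip{\psi'}{S\psi'}\le-2y(1-\tfrac12|\delta|^2)|\psi'|^2 .
\]
Consequently the singular values $\sigma_1\ge\dots\ge\sigma_n$ of
$g=\Phi(x,x_0;\nu)$ satisfy
\begin{equation}\label{gap}
\sigma_{m+1}/\sigma_m\le
\exp\Big(-2y\int_{x_0}^x(1-\tfrac12|\delta|^2)\,dz\Big).
\end{equation}

By the ergodic theorem the averages of $|\delta|^2$ converge to a bounded
function $u(S,X)$. It is invariant under the semigroup and under
simultaneous conjugation. On smooth functions,
$\ip{\phi}{\mathcal L_\nu\phi}_\rho=-\frac12\|\nabla_S\phi\|_\rho^2$.
Approximating $u$ in the graph norm gives $\nabla_Su=0$. So $u$ is a
conjugation invariant function of $X$ alone, and it equals the constant
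$\E|\delta|^2<2$. Therefore (\ref{gap}) tends to zero almost surely.

When $\sigma_{m+1}/\sigma_m$ is small, the singular value decomposition
shows that $g$ sends all of $\G$, outside a set of small volume, close to
one point. Thus $\iint|g[\xi]-g[\xi']|\,d\xi\,d\xi'\to0$. Now
$X(x)=g[X(x_0)]$. Given $S|_{[x_0,\infty)}$, the point $X(x_0)$ has the
bounded density $\rho(S(x_0),\cdot)$. This proves (\ref{attr}), and the
equivariance follows from that formula.

By Proposition \ref{burke}, $T_\nu$ preserves $\mu$, and
$X(-\,\cdot)=X_{-\bar\nu}^{\iota\tilde S}$. Hence
$T_{-\bar\nu}\,\iota\tilde S=\iota(\tilde S+aX_x)=\iota S$. The same holds
with $\nu$ and $-\bar\nu$ exchanged, so
$T_\nu^{-1}=\iota T_{-\bar\nu}\iota$. \qed

\subsection{Permutability and the lattice initial value problem}

\begin{prop}\label{perm}
For $\alpha\ne\beta$ the maps $T_\alpha$ and $T_\beta$ commute. Let $S$
have law $\mu$ and put $S^p=T_\alpha^{p_1}T_\beta^{p_2}S$ and
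$S_p=S^p(0)$. Assign $X_\alpha^{S^p}(0)$ to the edge $(p,p+e_1)$ and
$X_\beta^{S^p}(0)$ to the edge $(p,p+e_2)$. This is a lattice solution of
$R_{\alpha,\beta}$. Along every increasing lattice path it has the
following law.
\begin{itemize}
\item[\rm(i)] Each $S_p$ is uniform on $\G$.
\item[\rm(ii)] Let the edge of the path that leaves $p$ have parameter
$\nu$. Given all values up to $p$, its value $X$ has density proportional
to $\exp(4\operatorname{Im}\nu\,\tr S_pX)$.
\item[\rm(iii)] At the next vertex the value is
$K(X;\nu)\,S_p\,K(X;\nu)^{-1}$.
\end{itemize}
\end{prop}

\paragraph{Proof:}
Let $X=X_\alpha^S$, $V=X_\beta^S$ and $L(x)=L(X(x);\alpha,\beta)$. By
(\ref{int}), the fundamental solution for $T_\alpha S$ at $\zeta=\beta$
is $L(x)\Phi(x,x_0;\beta)L(x_0)^{-1}$. The matrices $L(x)$ stay in a
compact subset of $GL_n(\mathbb C)$. So (\ref{attr}), applied to $S$ and to
$T_\alpha S$, gives
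\[
Y:=X_\beta^{T_\alpha S}=L(X;\alpha,\beta)[V].
\]
In the same way $U:=X_\alpha^{T_\beta S}=L(V;\beta,\alpha)[X]$. By
Proposition \ref{refac}, equation (\ref{fact}) holds at every $x$. Its
leading coefficient is $K(U;\alpha)K(V;\beta)=K(Y;\beta)K(X;\alpha)$,
which with (\ref{dar}) gives $T_\alpha T_\beta S=T_\beta T_\alpha S$.

Statements (i) and (iii) are clear. For (ii), let $\mathcal F_p$ be
generated by $S^p|_{[0,\infty)}$. Given $\mathcal F_p$, the value on an
edge $(p,p+e)$ has the stated density, by the Markov property of the
diffusion. Apply Proposition \ref{weyl} to the reversed diffusion of
Proposition \ref{burke}. It shows that the Riccati solution of this edge
on $[0,\infty)$ is $\mathcal F_{p+e}$-measurable, and hence so is
$S^p|_{[0,\infty)}$. So the $\mathcal F_p$ increase along the path, and
all values up to $p$ are $\mathcal F_p$-measurable. \qed

\subsection{Large values of the parameter}

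For $N\ge y_0$ we take the parameters $\nu_\pm=N(\mp1+i)$, for which
$a=1/(2N)$. We set
\[
\mathcal T_\pm=\theta_a\,T_{\nu_\pm},\qquad h=\frac{a^2}2=\frac1{8N^2}.
\]
These maps are steps of length $\pm h$ for equation (\ref{HM}).

\begin{prop}\label{cons}
For every $f\in C_c^\infty(\R)$,
\[
\big\|F\circ\mathcal T_\pm-F\mp h\dot F\big\|_{L^2(\mu)}\le C_f\,N^{-5/2}.
\]
\end{prop}

\paragraph{Proof:}
Write $\nu=N(\epsilon+i)$ with $\epsilon=\mp1$, and let $\kappa=[S,X]$,
so that $|\kappa|\le2|\delta|$. From $S^2=X^2=I$ we get
$SX+XS=2I-\delta^2$, and then
\[
2[S,\Pi_XS]=-2\kappa+\kappa\delta^2,\qquad [S,\kappa]=4\Pi_SX,\qquad
\Pi_XS-\Pi_SX=2\delta-\tfrac12\delta^3 .
\]
Since $X$ is of class $C^1$, equation (\ref{ric}) gives
\[
dX=N(2\Pi_XS+i\epsilon\kappa)\,dx,\qquad
d\kappa=[dS,X]+N(-2\kappa+\kappa\delta^2+4i\epsilon\,\Pi_SX)\,dx .
\]
Combining the two equations,
\[
2\,dX+i\epsilon\,d\kappa=i\epsilon\,[dS,X]
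+N\big(8\delta-2\delta^3+i\epsilon\kappa\delta^2\big)\,dx .
\]
Here $[dS,X]=-2\,dJ-[dS,\delta]$, by (\ref{cur}). Integrate against $f$
and use (\ref{conc}). The terms $\ip{f'}{\delta}$, $\ip{f'}{\kappa}$, the
It\^o integral $\int f[dS,\delta]$ and the cubic terms are all
$O(N^{-1/2})$ in $L^2(\mu)$. We obtain
\[
8N\ip{f}{S-X}=-2\ip{f'}{S}+2i\epsilon\ip{f}{j}+O(N^{-1/2}).
\]
Apply this to $f'$, and use $\ip{f}{T_\nu S}=\ip{f}{S}+a\ip{f'}{X}$:
\[
\ip{f}{T_\nu S}=\ip{f+af'+\tfrac12a^2f''}{S}-\epsilon h\,i\ip{f'}{j}+O(N^{-5/2}).
\]
The error is uniform on bounded subsets of $C_c^\infty(\R)$. Now replace
$f$ by $f(\cdot-a)$. By Taylor's formula and (\ref{mom}), the right hand
side becomes $F-\epsilon h\dot F+O(N^{-5/2})$. \qed

\subsection{Action on solutions}

Smooth solutions of (\ref{HM}) satisfy the zero curvature equation for
the matrices $i\nu S$ and
\begin{equation}\label{B}
B=\nu j+2i\nu^2S .
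\end{equation}
That equation uses the identity $[S,j]=2S_x$, whose left hand side is not
a classical product for Brownian paths. The next lemma, of Wong--Zakai
type, replaces it. Let $\varphi$ be a smooth probability density on
$[-1,1]$ and $\varphi_\ep=\ep^{-1}\varphi(\cdot/\ep)$. Put
$S_\ep=\varphi_\ep*S$ and $j_\ep=\varphi_\ep*j$.

\begin{lem}\label{wz}
Let $\mathcal E_\ep(x)=\int_0^x([S_\ep,j_\ep]-2\partial_zS_\ep)\,dz$. Then
$\|\mathcal E_\ep(x)\|_{L^2(\mu)}=O(\ep^{1/2})$, locally uniformly in $x$.
\end{lem}

\paragraph{Proof:}
Let $\chi_\ep$ be the distribution function of $\varphi_\ep$. Then
\[
S_\ep(z)=S(z-\ep)+\int_{z-\ep}^{z+\ep}\chi_\ep(z-u)\,dS(u),\qquad
j_\ep(z)=\int_{z-\ep}^{z+\ep}\varphi_\ep(z-u)\,dJ(u).
\]
Write the covariation as $[dS,dJ]=b\,du$, where $b$ is a smooth function
of $S$. It\^o's product rule gives
\[
[S_\ep,j_\ep](z)=[S(z-\ep),j_\ep(z)]
+\int(\chi_\ep\varphi_\ep)(z-u)\,b(u)\,du+r_\ep(z),
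\]
where $r_\ep(z)$ is a sum of two iterated integrals over
$[z-\ep,z+\ep]$. We integrate each term over $0\le z\le x$.

By the stochastic Fubini theorem and It\^o's isometry, the first term
gives $\int_0^x[S,dJ]+O(\ep^{1/2})$. Since
$\int\chi_\ep\varphi_\ep=\frac12$, the second gives
$\frac12\int_0^xb\,du+O(\ep)$. In $r_\ep(z)$, the part whose outer integral
is against the drift of $S$ is $O(\ep^{1/2})$. The rest is $O(1)$ in $L^2$
and has mean zero given the path up to $z-\ep$. Its values at distance
more than $2\ep$ are therefore orthogonal, and its integral is
$O(\ep^{1/2})$. The total is the Stratonovich integral
$\int_0^x[S,\circ\,dJ]+O(\ep^{1/2})$. Finally
$[S,\circ\,dJ]=[S,S\circ dS]=2\,dS$, and
$S_\ep-S=O(\ep^{1/2})$. \qed

\begin{prop}\label{sol}
If $S(t)$ is an admissible solution, then so is $T_\nu S(t)$, with the
same constant $C_0$.
\end{prop}

\paragraph{Proof:}
Property (A1) holds because $T_\nu$ preserves $\mu$. We prove (A2) in
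three steps. By (A1), functions of one time slice that converge in
$L^1(\mu)$ also converge after evaluation on $S(u)$ and integration in
$u$. We use this repeatedly.

\smallskip\emph{Step 1: a finite interval.}
By (A2), the mollified path has a version that is absolutely continuous
in $t$, with $\partial_tS_\ep=-i\partial_xj_\ep$. Let $\Phi_\ep(x,x_0)$ be
the fundamental solution for $i\nu S_\ep$, and put
$B_\ep=\nu j_\ep+2i\nu^2S_\ep$. Then
\[
\partial_t(i\nu S_\ep)-\partial_xB_\ep+[i\nu S_\ep,B_\ep]
=i\nu^2\partial_x\mathcal E_\ep ,
\]
and variation of constants gives
\begin{equation}\label{var}
\partial_t\Phi_\ep=B_\ep(x)\Phi_\ep-\Phi_\ep B_\ep(x_0)
+i\nu^2\int_{x_0}^x\Phi_\ep(x,z)\,\partial_z\mathcal E_\ep(z)\,\Phi_\ep(z,x_0)\,dz .
\end{equation}
The matrices $S_\ep$ are bounded and converge locally uniformly to $S$. So
on compact sets $\Phi_\ep\to\Phi$ in $C^1$, with deterministic bounds on
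$\Phi_\ep$, its inverse and its first derivatives. After an integration by
parts, Lemma \ref{wz} shows that the last term of (\ref{var}) tends to
zero in $L^1(\mu)$.

Let $\eta$ be a smooth probability density with compact support, and
$\eta_\ell=\eta(\cdot+\ell)$. Differentiate $\Phi_\ep(x,x_0)[\xi]$ in $t$ by
means of (\ref{var}), and integrate against
$dm_\ell=f(x)\eta_\ell(x_0)\,dx\,dx_0\,d\xi$. In the term with $B_\ep(x_0)$
integrate by parts in $\xi$. Then let $\ep\to0$; this is allowed because
$j_\ep$ is paired only with functions that converge boundedly in $C^1$.
With $\Xi=\Phi(x,x_0;\nu)[\xi]$ we obtain
\begin{equation}\label{fin}
\int\Xi\,dm_\ell\,\Big|_s^t=\int_s^t\Big(\int w_{B(x)}(\Xi)\,dm_\ell
+\int\Xi\,(\dv w_{B(x_0)})(\xi)\,dm_\ell\Big)du .
\end{equation}

\smallskip\emph{Step 2: the limit $\ell\to\infty$.}
Let $X=X^S_\nu$. By (\ref{attr}), $\int\Xi\,dm_\ell\to\ip{f}{X}$. In the
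first term on the right of (\ref{fin}), integrate $j$ by parts in $x$ and
use $\Xi_x=v_\nu(S,\Xi)$. The integrand becomes a Lipschitz function of
$\Xi$, with constant at most $C(1+|J(x)|)$. By (\ref{attr}) and the
Cauchy--Schwarz inequality, this term converges in $L^1(\mu)$ to
$\ip{f}{w_B(X)}$.

In the second term write $j=\partial_{x_0}\hat J$, with
$\hat J=J-J(-\ell)$, and integrate by parts in $x_0$. The derivative
$\partial_{x_0}\Xi$ is minus the derivative of $\Xi$ in $\xi$ along the
field $w_{i\nu S(x_0)}$, so we can integrate by parts in $\xi$ once more.
The term becomes $\int f(x)\,k(x_0,\xi)\,\Xi\,dx\,dx_0\,d\xi$, where
\[
k=\eta_\ell\,\dv w_{2i\nu^2S}-\eta_\ell'\,\dv w_{\nu\hat J}
-\eta_\ell\,\dv\big(w_{i\nu S}\,\dv w_{\nu\hat J}\big).
\]
The function $k$ is a divergence in $\xi$, so we may replace $\Xi$ by
$\Xi-X(x)$. Also $|k|\le C(1+|\hat J(x_0)|)$, and $\hat J$ is bounded in
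$L^2(\mu)$ on the support of $\eta_\ell$, uniformly in $\ell$. By
(\ref{attr}) the term tends to zero in $L^1(\mu)$. We have proved that
\begin{equation}\label{Xt}
\ip{f}{X(t)-X(s)}=\int_s^t\ip{f}{w_B(X)}\,du .
\end{equation}

\smallskip\emph{Step 3: the new current.}
Let $\tilde S=T_\nu S=S-aX_x$. By (A2) and (\ref{Xt}),
\[
\ip{f}{\tilde S(t)-\tilde S(s)}=\int_s^ti\ip{f'}{\,j-ia\,w_B(X)}\,du .
\]
It remains to check that, $\mu$-almost surely, $j-ia\,w_B(X)$ is the
current $\tilde j$ of $\tilde S$. Since $K$ is adapted and of class $C^1$,
(\ref{drift}) gives $d\tilde S=K(dS+4y\,\Pi_SX\,dx)K^{-1}$. Hence, by
(\ref{cur}),
\[
\tilde j=K\big(j+2y[S,X]\big)K^{-1}.
\]
Both candidates are anti-Hermitian, and relative to $X$ both have the same
diagonal blocks as $j$. Their $21$-blocks are
\[
\frac{\nu}{\bar\nu}\,(j_{21}-4yS_{21})\qquad\text{and}\qquad
j_{21}+2ia\,(\nu j_{21}+2i\nu^2S_{21}).
\]
These are equal, because $1+2ia\nu=\nu/\bar\nu$ and
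$a\nu^2=y\nu/\bar\nu$. \qed

\section{The Gibbs flow and continuum limits}\label{sec4}

\subsection{Existence and uniqueness}

\begin{prop}\label{uniq}
Let $S(t)$ be an admissible solution. Let $l=l_N\ge0$ be integers such
that $s\pm lh$ lies in its time interval and tends to a time $t$ of that
interval as $N\to\infty$. Then $\mathcal T_\pm^{\,l}\,S(s)\to S(t)$ in
probability.
\end{prop}

\paragraph{Proof:}
We treat the upper sign; the other case is the same. By Proposition
\ref{sol} and translation invariance, each $S^k(u)=\mathcal T_+^kS(u)$ is an
admissible solution with constant $C_0$. Put $u_k=s+(l-k)h$. Then
\[
F(\mathcal T_+^lS(s))-F(S(s+lh))
=\sum_{k=0}^{l-1}\big(F(\mathcal T_+S^k(u_{k+1}))-F(S^k(u_k))\big).
\]
By (A2) for $S^k$, the $k$-th term equals
\[
\big(F\circ\mathcal T_+-F-h\dot F\big)(S^k(u_{k+1}))
+\int_{u_{k+1}}^{u_k}\big(\dot F(S^k(u_{k+1}))-\dot F(S^k(u))\big)\,du .
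\]
By Proposition \ref{cons} and Lemma \ref{reg}(b), its $L^1$ norm is at most
$CN^{-5/2}+h\,\omega(h)$, with $C$ and $\omega$ independent of $k$ and $N$.
There are $O(N^2)$ terms, so the sum tends to zero. Also
$F(S(s+lh))\to F(S(t))$. All laws involved are at most $C_0\mu$, so they are
tight, and the claim follows. \qed

\begin{prop}\label{comp}
Let $(S^N(t),J^N(t))$, $t\in\R$, be measurable processes whose values are
pairs of continuous matrix functions of $x$, with $S^N$ uniformly bounded.
Suppose that
\begin{itemize}
\item[\rm(i)] the law of $(S^N(t),J^N(t))$ does not depend on $t$ and
converges weakly to the law of $(S,J)$ under $\mu$;
\item[\rm(ii)] $\E|J^N(x,t)|^2$ is bounded, uniformly in $N$ and locally
uniformly in $x$;
\item[\rm(iii)] for all $f,s,t$, we have
$\ip{f}{S^N(t)-S^N(s)}+i\int_s^t\ip{f''}{J^N(u)}\,du\to0$ in $L^1$.
\end{itemize}
Then every subsequence has a further subsequence along which the joint
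laws of $S^N$ at finitely many times converge to those of an admissible
solution. This solution has law $\mu$ at each time.
\end{prop}

\paragraph{Proof:}
By (i) and a diagonal argument, we can make the joint laws at rational
times converge. By (ii) and (iii),
\begin{equation}\label{equi}
\limsup_N\E|F(S^N(t))-F(S^N(s))|\le C_f|t-s| .
\end{equation}
Since the marginals are tight, the convergence extends to all real times.
The limit $S(t)$ is continuous in probability, so it has a measurable
version. It has law $\mu$ at each time.

Given $\ep>0$, choose a cylinder function $G$ with
$\|G-\dot F\|_{L^1(\mu)}<\ep$. By (i) and the uniform integrability
provided by (ii), we have $\E|G(S^N(u))+i\ip{f''}{J^N(u)}|<\ep$ for large
$N$. By (\ref{equi}) we may replace $\int_s^tG(S^N(u))\,du$ by a fixed
Riemann sum, with an error below $\ep$ in $L^1$ for large $N$. The same
holds for $S$. Now (iii) passes to the limit and gives (A2) up to an error
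$O(\ep)$ in $L^1$. Let $\ep\to0$. \qed

\begin{thm}\label{main}
There are Borel maps $\mathcal H_t:\Omega\to\Omega$, $t\in\R$, that preserve
the Gibbs measure $\mu$ and have the following properties.
\begin{itemize}
\item[\rm(i)] For $\mu$-almost every $S_0$, the function
$S(x,t)=(\mathcal H_tS_0)(x)$ solves the Heisenberg equation
\textup{(\ref{HM})} in the sense of distributions on $\R^2$, with the
current \textup{(\ref{cur})} and with $S(\cdot,0)=S_0$. It is locally
H\"older continuous, of every order below $1/2$ in $x$ and below $1/4$ in
$t$.
\item[\rm(ii)] Every admissible solution satisfies
$S(t)=\mathcal H_{t-s}S(s)$ almost surely, for all $s$ and $t$. In
particular it is determined by its initial value.
\item[\rm(iii)] Almost everywhere,
$\mathcal H_{t+s}=\mathcal H_t\mathcal H_s$, and $\mathcal H_t$ commutes with
translations, with $U(n)$ and with all the Darboux transformations $T_\nu$.
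\item[\rm(iv)] If $l\in\mathbb Z$ and $lh\to t$ as $N\to\infty$, then
$\mathcal T_\pm^{\,l}\to\mathcal H_{\pm t}$ in $\mu$-measure.
\end{itemize}
\end{thm}

\paragraph{Proof:}
Let $S_0$ have law $\mu$. Put $S^N(t)=\mathcal T_+^{\lfloor t/h\rfloor}S_0$ and
let $J^N(t)$ be its integrated current (\ref{cur}). Conditions (i) and (ii)
of Proposition \ref{comp} hold because $\mathcal T_+$ preserves $\mu$.
Condition (iii) follows by summing Proposition \ref{cons} over the steps.
So there is an admissible solution $\bar S(t)$, $t\in\R$, with law $\mu$ at
each time.

Apply Proposition \ref{uniq} to $\bar S$ with $s=0$. For $t\ge0$ and
$l\ge0$ with $lh\to t$, the maps $\mathcal T_\pm^{\,l}$ converge in
$\mu$-measure. Call the limits $\mathcal H_{\pm t}$. Then
$\bar S(t)=\mathcal H_t\bar S(0)$ for all real $t$, so $\mathcal H_t$ preserves
$\mu$. For any admissible solution, (A1) and Proposition \ref{uniq} now give
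(ii). Applied to $\bar S$, statement (ii) gives the group law. Translations,
conjugations and the $T_\nu$ take admissible solutions to admissible
solutions, so (ii) also gives the rest of (iii).

The measure preserving bijections of $(\Omega,\mu)$ form a topological group
under convergence in measure. Taking inverses therefore extends (iv) to
negative $l$.

On $(\Omega,\mu)$ the process $\mathcal H_tS_0$ has the law of $\bar S$. By
Lemma \ref{reg}(a) and Kolmogorov's criterion it has a version with the
stated H\"older continuity, and we choose this version. By Lemma
\ref{reg}(b) the integral in (A2) is a limit of Riemann sums in $L^1$, so
(A2) holds for this version too. By continuity it holds almost surely for
all $f$, $s$ and $t$ at once. This is (i). \qed

\begin{rem}\label{crit}
By (ii), all the limits in Proposition \ref{comp} have the same law. So any
sequence that satisfies the three conditions of that proposition converges
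in law, at any finite set of times, to $\mathcal H_tS_0$ with $S_0\sim\mu$.
The approximating dynamics need not be integrable.
\end{rem}

\subsection{The continuum limit of the Yang-Baxter lattice}

We keep the YB map fixed and lower the temperature of the initial data.

\begin{thm}\label{limit}
For $N\ge y_0$, consider the lattice solution of $R_{1+i,-1+i}$ whose
initial values on the staircase have the law \textup{(i)--(iii)} of
Proposition \ref{perm}, with $\alpha=N(1+i)$ and $\beta=N(-1+i)$. These
solutions can be realized on $(\Omega,\mu)$, for all $N$ together, so that
the following holds. If $p=p^N\in\mathbb Z^2$ and
\[
-\frac{p_1+p_2}{2N}\to x,\qquad \frac{p_2-p_1}{8N^2}\to t,
\]
then the values on the edges $(p,p+e_1)$ and $(p,p+e_2)$ converge in
probability to $(\mathcal H_tS_0)(x)$.
\end{thm}

\paragraph{Proof:}
We have $R_{\alpha,\beta}=R_{1+i,-1+i}$, and we use the realization of
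Proposition \ref{perm}. Since $\alpha=\nu_-$ and $\beta=\nu_+$,
\[
T_\alpha^{p_1}T_\beta^{p_2}
=\theta_{-a(p_1+p_2)}\,\mathcal T_-^{\,p_1}\,\mathcal T_+^{\,p_2}.
\]
The hypotheses give $p_2h\to t/2$ and $p_1h\to-t/2$. By Theorem
\ref{main}(iv) and the continuity of composition, the product converges in
measure to $\theta_x\mathcal H_{t/2}\mathcal H_{t/2}=\theta_x\mathcal H_t$.
Evaluating at the origin gives $S_p\to(\mathcal H_tS_0)(x)$. By (\ref{conc}),
the two edge values differ from $S_p$ by $O(N^{-1/2})$ in $L^2$. \qed

\subsection{The Ishimori chain}

Let $n=2$. The chain of Ishimori \cite{ish} is the system for unit vectors
$s_l\in\R^3$, $l\in\mathbb Z$, given by
\begin{equation}\label{chain}
\dot s_l=c_l-c_{l-1},\qquad c_l=\frac{2\,s_l\times s_{l+1}}{1+s_l\cdot s_{l+1}} .
\end{equation}
Let $\mu_\ep$ be the law of the stationary Markov chain on the sphere with
transition density proportional to $(1+s\cdot s')^{4/\ep}$. This is a Gibbs
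measure of (\ref{chain}). It is proved in \cite{akv} that (\ref{chain}) has a
global solution for almost every Gibbs datum and that these solutions
preserve the Gibbs measure.

\begin{cor}\label{ishi}
Let $s_l(t)$ be a random solution of \textup{(\ref{chain})} with law
$\mu_\ep$ at each time. Put $S^\ep(\ep l,t)=s_l(t/\ep^2)\cdot\sigma$ and
interpolate linearly in $x$. As $\ep\to0$, the joint law of $S^\ep$ at any
finite set of times converges to that of $\mathcal H_tS_0$ with $S_0\sim\mu$.
\end{cor}

\paragraph{Proof:}
Let $J^\ep$ be piecewise linear, with $J^\ep(0)=0$ and with increment
$i\,c_l\cdot\sigma$ on $[\ep l,\ep(l+1)]$. We check the conditions of
Proposition \ref{comp}.

Given $s_l$, the law of $s_{l+1}$ is symmetric about the axis $s_l$, and
$(1+s_l\cdot s_{l+1})/2$ has density proportional to $u^{4/\ep}$ on $[0,1]$.
Thus $\E|s_{l+1}-s_l|^2=\ep+O(\ep^2)$, and the fourth moments of
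$s_{l+1}-s_l$ and of $c_l$ are $O(\ep^2)$. Both $c_l$ and
$s_l\times(s_{l+1}-s_l)$ are martingale differences, and they differ by
$O(\ep^{3/2})$ in $L^2$. This gives (ii). The diffusion approximation theorem
for Markov chains \cite[Section 11.2]{strv}, applied to the pair
$(S^\ep,J^\ep)$, gives (i), since $SS_x=i(s\times s_x)\cdot\sigma$.

Summation by parts in (\ref{chain}) gives
\[
\frac{d}{dt}\,\ep\sum_lf(\ep l)\,s_l(t/\ep^2)
=-\sum_l\frac{f(\ep l+\ep)-f(\ep l)}{\ep}\,c_l(t/\ep^2).
\]
After multiplication by $\sigma$, the right hand side is exactly
$-i\ip{f''}{J^\ep}$. The sum under the derivative is $\ip{f}{S^\ep}+O(\ep)$.
This is (iii), and Remark \ref{crit} applies. \qed

\subsection{White noise and the nonlinear Schr\"odinger equation}

Let $S_*=\operatorname{diag}(I_{n-m},-I_m)$, and let
$\Gamma=U(n-m)\times U(m)$ be its stabilizer. The Hasimoto transformation
associates to a path $S$ an $(n-m)\times m$ matrix function $q$ by
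\begin{equation}\label{hasi}
S=gS_*g^{-1},\qquad g^{-1}g_x=\begin{pmatrix}0&q\\-q^*&0\end{pmatrix},
\qquad g(x)\in U(n).
\end{equation}
The path $S$ determines $q$ up to $q\mapsto u_1qu_2^*$ with a constant
$(u_1,u_2)\in\Gamma$, and $q$ determines $S$ up to conjugation. For smooth
functions, equation (\ref{HM}) modulo $U(n)$ is equivalent to the focusing
equation
\begin{equation}\label{NLS}
iq_t=q_{xx}+2\,qq^*q
\end{equation}
modulo a time dependent element of $\Gamma$ \cite{zt,tu}. For $n=2$ this is
the cubic NLS equation, and $\Gamma$ acts by a constant phase. For $m=1$ it
is the Manakov system.

Let $\mathcal W$ be the probability space of matrix white noises, with
independent circularly symmetric complex entries and
$\E\,q_{kl}(x)\overline{q_{kl}(x')}=\frac14\delta(x-x')$. For such $q$ we read
(\ref{hasi}) as a Stratonovich equation. We write $\mathcal W/\Gamma$ for
$\mathcal W$ with the $\sigma$-algebra of $\Gamma$-invariant events.

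\begin{cor}\label{nls}
The Hasimoto transformation carries $\mathcal H_t$ to a one-parameter group of
measure preserving transformations of $\mathcal W/\Gamma$. The Hasimoto
transform of every admissible solution of \textup{(\ref{HM})} is a trajectory
of this group. In this sense white noise on the line is invariant for
\textup{(\ref{NLS})} modulo $\Gamma$.
\end{cor}

\paragraph{Proof:}
In (\ref{hasi}) the frame $g$ is parallel along $S$, and $|S_x|^2=8|q|^2$ for
smooth paths. So (\ref{hasi}) is the stochastic development of the Brownian
motion $\int q\,dx$ on $\G$; see \cite[Chapters 2 and 3]{hsu}. If $q$ is white
noise and $g(0)$ is an independent Haar matrix, then $S$ has law $\mu$. The
anti-development recovers $(q,g(0))$ from $S$ up to the action of $\Gamma$. The
group $U(n)$ acts on $g(0)$ only, and transitively. Hence, modulo null sets,
the $U(n)$-invariant events of $S$ are exactly the $\Gamma$-invariant events
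of $q$. The statements now follow from Theorem \ref{main}(ii) and (iii). \qed

\begin{rem}
We do not give a meaning to the product $qq^*q$ for white noise. Equation
(\ref{NLS}) is understood through (\ref{hasi}), where the only nonlinear term
is the stochastic integral (\ref{cur}).
\end{rem}

\section{Conclusion}\label{sec5}

Binomial Lax matrices give a commuting family of measure preserving
transformations of Brownian paths, whose permutability is described by a YB
map. For large parameters these transformations approximate the Heisenberg
magnet, and they act on all of its admissible solutions. These facts gave
existence and uniqueness of the Gibbs flow for every complex Grassmannian, and
identified it as the continuum limit of the YB lattice and of the Ishimori
chain.

Several questions remain. The first concerns the phase of the NLS solution,
which Corollary \ref{nls} leaves undetermined. Heuristically, waves of
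frequency near $k$ pass a given point at a rate proportional to $|k|$, and each
turns the phase by an amount of order $1/k$. This suggests that on the line the
variance of the phase diverges logarithmically, so that no natural choice of
phase exists. We have not proved this. We have also not treated the circle, the
defocusing equation, which corresponds to the non-compact dual of $\G$, or the
convergence of smooth solutions with mollified data. Finally, it would be
interesting to know which continuum dynamics arise in the same way from the
binomial matrices of \cite{kp} whose leading term is not the identity.

\begin{thebibliography}{99}

\bibitem{ac} S. Albeverio and A. B. Cruzeiro, Global flows with invariant (Gibbs)
measures for Euler and Navier--Stokes two dimensional fluids, Comm. Math. Phys.
129 (1990), 431--444.

\bibitem{amb} L. Ambrosio, Transport equation and Cauchy problem for BV vector
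fields, Invent. Math. 158 (2004), 227--260.

\bibitem{akv} Y. Angelopoulos, R. Killip and M. Visan, Invariant measures for
integrable spin chains and an integrable discrete nonlinear Schr\"odinger
equation, SIAM J. Math. Anal. 52 (2020), 135--163.

\bibitem{dl} R. J. DiPerna and P.-L. Lions, Ordinary differential equations,
transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

\bibitem{drin} V. G. Drinfeld, On some unsolved problems in quantum group theory,
Lecture Notes in Math. 1510, Springer, 1992, 1--8.

\bibitem{gv} V. M. Goncharenko and A. P. Veselov, Yang-Baxter maps and matrix
solitons, in: New Trends in Integrability and Partial Solvability, Kluwer, 2004,
191--197.

\bibitem{hkv} B. Harrop-Griffiths, R. Killip and M. Visan, Sharp well-posedness
for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024), e6.

\bibitem{has} H. Hasimoto, A soliton on a vortex filament, J. Fluid Mech. 51
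(1972), 477--485.

\bibitem{hof} T. Hoffmann, Discrete Hashimoto surfaces and a doubly discrete
smoke-ring flow, in: Discrete Differential Geometry, Birkh\"auser, 2008, 95--115.

\bibitem{hsu} E. P. Hsu, Stochastic Analysis on Manifolds, Amer. Math. Soc., 2002.

\bibitem{ish} Y. Ishimori, An integrable classical spin chain, J. Phys. Soc. Japan
51 (1982), 3417--3418.

\bibitem{km} P. Kazakopoulos and A. L. Moustakas, Nonlinear Schr\"odinger equation
with random Gaussian input: distribution of inverse scattering data and
eigenvalues, Phys. Rev. E 78 (2008), 016603.

\bibitem{kmv} R. Killip, J. Murphy and M. Visan, Invariance of white noise for KdV
on the line, Invent. Math. 222 (2020), 203--282.

\bibitem{kv} R. Killip and M. Visan, KdV is well-posed in $H^{-1}$, Ann. of Math.
190 (2019), 249--305.

\bibitem{kp} T. E. Kouloukas and V. G. Papageorgiou, Poisson Yang-Baxter maps with
binomial Lax matrices, J. Math. Phys. 52 (2011), 073502; arXiv:1106.0214.

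\bibitem{kip} \v Z. Krajnik, E. Ilievski and T. Prosen, Integrable matrix models in
discrete space-time, SciPost Phys. 9 (2020), 038.

\bibitem{krp} \v Z. Krajnik and T. Prosen, Kardar--Parisi--Zhang physics in
integrable rotationally symmetric dynamics on discrete space-time lattice, J. Stat.
Phys. 179 (2020), 110--130.

\bibitem{oy} N. O'Connell and M. Yor, Brownian analogues of Burke's theorem,
Stochastic Process. Appl. 96 (2001), 285--304.

\bibitem{oqv} T. Oh, J. Quastel and B. Valk\'o, Interpolation of Gibbs measures with
white noise for Hamiltonian PDE, J. Math. Pures Appl. 97 (2012), 391--410.

\bibitem{psw} U. Pinkall, B. Springborn and S. Wei{\ss}mann, A new doubly discrete
analogue of smoke ring flow and the real time simulation of fluid flow, J. Phys. A
40 (2007), 12563--12576.

\bibitem{qv} J. Quastel and B. Valk\'o, KdV preserves white noise, Comm. Math. Phys.
277 (2008), 707--714.

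\bibitem{su} M. Sasada and R. Uozumi, Yang-Baxter maps and independence preserving
property, Electron. J. Probab. 29 (2024).

\bibitem{strv} D. W. Stroock and S. R. S. Varadhan, Multidimensional Diffusion
Processes, Springer, 1979.

\bibitem{sv} Yu. B. Suris and A. P. Veselov, Lax matrices for Yang-Baxter maps,
J. Nonlinear Math. Phys. 10, suppl. 2 (2003), 223--230.

\bibitem{tak} L. A. Takhtajan, Integration of the continuous Heisenberg spin chain
through the inverse scattering method, Phys. Lett. A 64 (1977), 235--237.

\bibitem{tu} C.-L. Terng and K. Uhlenbeck, Schr\"odinger flows on Grassmannians, in:
Integrable Systems, Geometry, and Topology, Amer. Math. Soc., 2006, 235--256.

\bibitem{ves} A. P. Veselov, Yang-Baxter maps and integrable dynamics, Phys. Lett. A
314 (2003), 214--221.

\bibitem{zt} V. E. Zakharov and L. A. Takhtajan, Equivalence of the nonlinear
Schr\"odinger equation and the equation of a Heisenberg ferromagnet, Theoret. and
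Math. Phys. 38 (1979), 17--23.

\end{thebibliography}

\end{document}
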